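\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\fx}{\mathfrak{x}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Colliding bubbles for the energy-critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global solutions of the focusing energy-critical wave equation in dimension $N\geq5$ in which many bubbles collide at one point in infinite time. They converge in the energy space to a ground state plus a cluster of ground states of both signs. The bubbles of the cluster have size of order $t^{-\frac4{N-4}}$ and mutual distances of order $t^{-\frac2{N-4}}$. The limiting shape of such a cluster must be a central configuration, and every nondegenerate central configuration occurs.
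\end{abstract}

\maketitle

\section{Introduction}

This paper deals with real solutions of the focusing energy-critical wave equation
\begin{equation}\label{eq}
\partial_t^2u=\Delta u+f(u)\ \text{ in }\R^N,\qquad f(u)=|u|^{p-1}u,\quad p=\frac{N+2}{N-2},
\end{equation}
with $N\geq5$. The Cauchy problem is locally well posed in $\cE=\dot H^1\times L^2$ \cite{KM,BCLPZ}. The flow conserves
\[
E(u,\partial_tu)=\int\Big(\frac12|\partial_tu|^2+\frac12|\nabla u|^2-F(u)\Big),\qquad F(u)=\frac{|u|^{p+1}}{p+1}.
\]
Let $m=\frac{N-2}2$ and $v_\lambda(x)=\lambda^{-m}v(x/\lambda)$. The ground state
\[
W(x)=\Big(1+\frac{|x|^2}{N(N-2)}\Big)^{-m}
\]
solves $\Delta W+f(W)=0$, and so do the bubbles $\pm W_\lambda(\cdot-x_0)$, all with the same energy.

According to the soliton resolution conjecture, a solution bounded in $\cE$ splits into a free wave and finitely many decoupled solitons. This is known for radial solutions \cite{DKM13,DKM23,JL}, and along a sequence of times for general solutions in dimensions $3,4,5$ \cite{DJKM}. These theorems do not say which arrangements of solitons occur. Solitons with distinct velocities were superposed by Martel and Merle \cite{MM}. For bubbles that are asymptotically at rest, two arrangements have been realized. In a \emph{tower}, the bubbles have the same center and very different scales; see Jendrej \cite{Jw}, and also \cite{CHS} in dimension $3$ and \cite{HK} for wave maps. In the second arrangement, bubbles of comparable scales concentrate at \emph{distinct} points; see Jendrej and Martel \cite{JM} for $N=5$ and Gu, Jendrej and Zhao \cite{GJZ} for $N=4$.

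Decoupling allows a third possibility, a \emph{cluster}: the scales are comparable, and the centers converge to the same point while staying far apart relative to the scales. The non-radial rigidity theorems of Jendrej, Zhang and Zhao \cite{JZZ} for \eqref{eq}, and of Kim and Merle \cite{KiM} for the heat equation, exclude such collisions by hypothesis. The known collisions for \eqref{eq} are due to Kadar \cite{Ka} for $N=3$ and to Collot and Li \cite{CL} for $N=4$. They take place in finite time, between Lorentz-boosted solitons that approach the singular point along different straight lines.

We show that bubbles also collide under the sole effect of their interactions, with velocities tending to zero and without radiation. To state the result, let $y_1,\dots,y_J\in\R^N$ be distinct and let $\mu_1,\dots,\mu_J$ be nonzero reals. We call $(y,\mu)$ a \emph{central configuration} if, for some $\omega>0$ and all $j$,
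\begin{equation}\label{cc}
\sum_{j'\neq j}\frac{\mu_{j'}}{|y_{j'}-y_j|^{N-2}}=-1,\qquad
\sum_{j'\neq j}\mu_j\mu_{j'}\frac{y_{j'}-y_j}{|y_{j'}-y_j|^{N}}=\omega y_j .
\end{equation}
Fix $z\in\R^N$ and set
\[
\gamma=\frac2{N-4},\quad A=W(z),\quad a=\|\partial_1W\|_{L^2}^2,\quad \kappa=\int W^p,\quad c_W=(N(N-2))^m .
\]
Replacing $(y,\mu)$ by $(sy,s^{N-2}\mu)$ multiplies $\omega$ by $s^{N-4}$. Hence every central configuration can be \emph{normalized} so that $\omega=a\gamma^2c_W/(2\kappa A^2)$. We attach to it signs $\sigma_j=\pm1$ and sizes $\ell_j>0$ by
\begin{equation}\label{mu}
\mu_j=c_WA^{-1}\sigma_j\ell_j^m .
\end{equation}
Let $G$ be the matrix with zero diagonal and off-diagonal entries $|y_j-y_{j'}|^{2-N}$. The configuration is \emph{nondegenerate} if there is a finite group $\cG\subset O(N)$, possibly trivial, which fixes $z$ and permutes the weighted points $(y_j,\mu_j)$, such that $G$ is invertible on the $\cG$-invariant vectors of $\R^J$.

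\begin{thm}\label{main}
Let $N\geq5$, $z\in\R^N$, and let $(y,\mu)$ be a normalized nondegenerate central configuration. There exist $T_0,\theta>0$, a solution $u$ of \eqref{eq} on $[T_0,\infty)$ and continuous curves $x_j(t)$ such that $|t^\gamma x_j(t)-y_j|\lesssim t^{-\theta}$ and
\[
\Big\|u(t)-W(\cdot-z)-\sum_{j=1}^J\sigma_jW_{\ell_jt^{-2\gamma}}(\cdot-x_j(t))\Big\|_{\dot H^1}+\|\partial_tu(t)\|_{L^2}\lesssim t^{-\theta}.
\]
Such configurations exist for every $z$ and every $J\geq17$.
\end{thm}

The equations \eqref{cc} are also necessary.

\begin{thm}\label{converse}
Let $N\geq5$, $J\geq2$, $\sigma_j=\pm1$, and let $u$ be a solution of \eqref{eq} such that
\[
\Big\|u(t)-W(\cdot-z)-\sum_{j=1}^J\sigma_jW_{\lambda_j(t)}(\cdot-x_j(t))\Big\|_{\dot H^1}+\|\partial_tu(t)\|_{L^2}\to0
\]
as $t\to\infty$. Suppose that $t^{2\gamma}\lambda_j(t)\to\ell_j>0$ and $t^\gamma x_j(t)\to y_j$, with distinct $y_j$. Then $(y,\mu)$, with $\mu$ given by \eqref{mu}, is a normalized central configuration.
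\end{thm}

To our knowledge, Theorem \ref{main} gives the first collision of bubbles for \eqref{eq} in infinite time, and the first one without relative velocity. Both signs always occur in the cluster. Indeed, the first equation in \eqref{cc} requires a negative weight. Multiplying the second by $y_j$, summing, and using the first gives
\begin{equation}\label{summu}
2\omega|y|^2=\sum_j\mu_j ,
\end{equation}
which requires a positive one. By contrast, radial two-bubbles with opposite signs do not exist \cite{Jn}. We do not treat dimensions $3$ and $4$, degenerate configurations, or clusters with other rates.

Collisions have been constructed for other equations, such as the mass-critical Schr\"odinger equation \cite{MR}, the Hartree equation \cite{GSW} and the Keller--Segel system \cite{CGMN}. Clusters are also familiar in critical elliptic problems \cite{PV}. Our example, a positive bubble surrounded by a ring of negative ones, has the geometry used in \cite{dPMPP,PRV}. An analogy with the central configurations of celestial mechanics was noted in \cite{JZZ}, for the limiting scales of separated bubbles.

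Let us describe the proof. Formally, centers and scales obey Newton's law for the potential $V$ in \eqref{defV}. The first equation in \eqref{cc} says that the field created at each small bubble by all the other bubbles vanishes. The scales therefore sit at a saddle point of $V$, around which they move on the short time scale $t^{1-\gamma}$. The second equation says that the centers contract homothetically, on the time scale $t$.

The framework is that of Jendrej's two-bubble constructions \cite{Js,Jw}. We solve backwards from large times and pass to the limit as in \cite{Me}, correct the modulation parameters by a localized virial term as in \cite{RS,Js,Jw}, and select the unstable directions by Brouwer's theorem as in \cite{CMM}. Momenta corrected in a similar way appear in \cite{JKL}. The new difficulty is that the moving centers exchange energy with the remainder and with the oscillations of the scales at a rate of order $1/t$. A Gronwall argument would then lose a fixed power of $t$. We avoid this loss through an analogue for \eqref{eq} of Sundman's monotone function from the theory of total collisions \cite{Wi}. It is built from a virial functional that dilates the cluster once and each of its bubbles twice.

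\section{Preliminaries}

This section fixes the notation and gathers the static estimates. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and norm of $L^2$, and $\|\cdot\|_q$ for the norm of $L^q$. We set $2^*=\frac{2N}{N-2}$, $r=\frac{2N}{N+2}$, $\bar p=\min(p,2)$ and $\Lambda=m+x\cdot\nabla$. Since $N\geq5$, we have $\nabla W\in L^2\cap L^r$ and $b:=\|\Lambda W\|^2<\infty$.

The operator $L=-\Delta-f'(W)$ has exactly one negative eigenvalue $-\nu^2$, with a radial, exponentially decaying eigenfunction $Y$, $\|Y\|=1$. Its kernel in $\dot H^1$ is spanned by $\Lambda W$ and the components of $\nabla W$ \cite[Appendix D]{Re}. All these functions are mutually orthogonal in $L^2$. Given $0<\varrho\leq\sqrt b/(4J)$, we fix a radial $Z\in C_c^\infty$ with
\[
\la Z,\Lambda W\ra=b,\qquad\|Z-\Lambda W\|\leq\varrho .
\]

Solutions are those of \cite{KM,BCLPZ}. They depend continuously on their data and satisfy the local conservation law for the momentum. We also use the following consequence of the local theory, as in \cite[Appendix A]{Jw}.

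\begin{lem}\label{cauchy}
For every $A_0$ there is $\eta_0>0$ with the following property. Let $\mathcal K$ be a compact subset of the ball of radius $A_0$ in $\cE$. A solution that stays within $\eta_0$ of $\mathcal K$ does not blow up in finite time. A sequence of such solutions on a compact interval has a subsequence converging weakly in $\cE$, at each time, to a solution.
\end{lem}

\begin{proof}
Consider data of norm at most $A_0+1$. If their free evolution is small in $L^{2(N+1)/(N-2)}_{t,x}$ on an interval, the solution exists there and has bounded Strichartz norms. By compactness and Strichartz estimates, this applies on an interval of fixed length to all data within $\eta_0$ of $\mathcal K$. This gives the first claim, and uniform Strichartz bounds for the sequence. A subsequence converges weakly at each time and strongly in $L^p_{\rm loc}$. The limit solves \eqref{eq} in distributions and has finite Strichartz norms, so it is a solution.
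\end{proof}

From now on, $j,j'$ range over $1,\dots,J$ and $i,k$ over $0,\dots,J$. For $\bl=(\lambda_j)$ and $\bx=(x_j)$, put $q_j=\sigma_j\lambda_j^m$ and
\begin{equation}\label{defV}
V(\bl,\bx)=-\kappa A\sum_jq_j-\kappa c_W\sum_{j<j'}\frac{q_jq_{j'}}{|x_j-x_{j'}|^{N-2}},\qquad V(s^2\bl,s\bx)=s^{2m}V(\bl,\bx).
\end{equation}
Differentiating, we see that $(y,\mu)$ is a normalized central configuration if and only if
\begin{equation}\label{ccV}
\nabla_{\bl}V(\ell,y)=0,\qquad\nabla_{\bx}V(\ell,y)=-am\gamma^2y .
\end{equation}
In that case $V(\ell,y)=-\frac12a\gamma^2|y|^2$ by homogeneity, so $(\ell,y)$ is a critical point of $V/|\bx|^{2m}$. We denote the blocks of the Hessian of $V$ at $(\ell,y)$ by $H_{\lambda\lambda},H_{\lambda x},H_{x\lambda},H_{xx}$. Since $V$ is quadratic in $(q_j)$ and critical in these variables,
\begin{equation}\label{hess}
H_{\lambda\lambda}=-\kappa c_W\,BGB,\qquad B=\operatorname{diag}(m\sigma_j\ell_j^{m-1}).
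\end{equation}

\begin{lem}\label{ring}
Nondegenerate central configurations exist for every $z$ and every $J\geq17$.
\end{lem}

\begin{proof}
Take the origin and the vertices of a regular $n$-gon, $n=J-1$, on the unit circle of a plane orthogonal to $z$. Let $\cG$ be the cyclic group of rotations of the polygon. Since $n^2>(2\pi)^3$,
\[
\Sigma:=\sum_{l=1}^{n-1}\Big(2\sin\frac{\pi l}n\Big)^{2-N}>2\Big(\frac n{2\pi}\Big)^{3}>2n .
\]
On invariant vectors, $G$ acts by $(v_{\rm center},v_{\rm ring})\mapsto(nv_{\rm ring},v_{\rm center}+\Sigma v_{\rm ring})$, which is invertible. The first equation in \eqref{cc} holds with weight $-1/n$ at the vertices and $\Sigma/n-1$ at the origin. By symmetry, the second holds for some real $\omega$. Then \eqref{summu} gives $2n\omega=\Sigma/n-2>0$.
\end{proof}

In the rest of the paper $J\geq2$, and we fix signs $\sigma_j$, sizes $\ell_j>0$ and distinct points $y_j$. The equations \eqref{cc} are not assumed before Section \ref{secboot}. For large $t$, let
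\[
R=t^{-\gamma},\qquad\e=R^m=R/t\leq R^{3/2}.
\]
We consider parameters $(\lambda_0,x_0)$ close to $(1,z)$ and
\[
\lambda_j=R^2(\ell_j+\delta_j),\qquad x_j=R(y_j+\zeta_j),
\]
with $\delta,\zeta$ small. Thus $|q_j|\approx\e^2$. With $\sigma_0=1$, we set
\begin{gather*}
\varphi^{[i]}=\sigma_i\lambda_i^{-N/2}\varphi\Big(\frac{\cdot-x_i}{\lambda_i}\Big),\qquad U_i=\sigma_iW_{\lambda_i}(\cdot-x_i)=\lambda_iW^{[i]},\\
U=\sum_iU_i,\qquad\Phi=\sum_if(U_i),\qquad\cV=\sum_if'(U_i),\qquad\Theta=(1+|x|/R)^{-2m}.
\end{gather*}
Let $\rho_0=\frac14\min_{j\ne j'}|y_j-y_{j'}|$ and $\Omega_j=B(x_j,\rho_0R)$, and let $\Omega_0$ be the complement of these balls. The formula for $W$ gives
\begin{gather}
|U_k|\lesssim\Theta\lesssim|U_i|\ \text{ on }\Omega_i\text{ for }k\neq i,\qquad
|\nabla^nU_j|\lesssim\frac{\Theta}{(R+|x|)^{n}}\ \text{ if }|x-x_j|\gtrsim R,\label{point}\\
\|\Theta\|_{2^*}\lesssim\e,\qquad\|\Theta\|\lesssim\e R,\qquad\int\Theta^p+\int_{|x|\lesssim R}\big(|U_j|+R|\nabla U_j|\big)\lesssim R^N=\e^2R^2.\label{norms}
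\end{gather}
For $j'\neq j$ and $n=0,1$, it also gives
\begin{equation}\label{tail}
R^n\nabla^nU_{j'}(x_j)=c_Wq_{j'}R^n\nabla^n_{x_j}|x_j-x_{j'}|^{2-N}+O(R^2).
\end{equation}

\begin{lem}\label{inter}
\begin{itemize}
\item[(a)] We have $|f(U)-\Phi|\lesssim\cV\Theta$, $\|\cV\Theta\|_r\lesssim\e R$ and $\int\cV\Theta^2\lesssim\e^2R$.
\item[(b)] For $i\neq k$, we have $\|f'(U)-\cV\|_{N/2}+\|U_if'(U_k)\|_r+\int|W^{[i]}W^{[k]}|\lesssim R$.
\item[(c)] Suppose that $|\nabla\varphi|\lesssim1/R$ on $\Omega_j$, that $|\varphi|\lesssim1$ on $\Omega_0\cup\Omega_j$, and that $\int_{\Omega_{j'}}|\varphi|\lesssim R^N$ for $j'\neq j$. Then $\la f(U_j),\varphi\ra=\kappa q_j\varphi(x_j)+O(\e^2R)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The pointwise bound follows from \eqref{point} on each $\Omega_i$. Next, $f'(U_j)\lesssim R^2|x-x_j|^{-3}$ and $3<N/r=m+2$, so $\|f'(U_j)\Theta\|_r\lesssim R^{m+1}$. The same bound holds for $f'(U_0)\Theta\lesssim(1+|x|)^{-4}(R/|x|)^{m+1}$. The last estimate follows by H\"older's inequality.

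(b) On $\Omega_i$, the $L^{N/2}$ norms of $f'(U)-f'(U_i)$ and of $f'(U_k)$ are $\lesssim\|\Theta\|_{2^*}^{\bar p-1}\lesssim R^{\min(2,m)}$. Outside $\Omega_i$, the $L^{2^*}$ norm of $U_i$ is $\lesssim\e$. This bounds the first two terms. For the third, use $|W^{[j]}|\lesssim R^{N-4}|x-x_j|^{2-N}$ and $|W^{[0]}|\lesssim(1+|x|)^{2-N}$. The integral is $\lesssim R^{N-4}$.

(c) We have $\int f(U_j)=\kappa q_j$ and $\int|f(U_j)||x-x_j|\lesssim\e^2R^2$. Outside $\Omega_j$, use $|f(U_j)|\lesssim\Theta^p$ and \eqref{norms}.
\end{proof}

\section{Modulation analysis}

We now derive the equations of motion of the parameters. Our standing assumption is the following.

\smallskip
\noindent(H) The solution is $u=U+g$, where $\la Z^{[i]},g\ra=0$ and $\la(\nabla W)^{[i]},g\ra=0$ for all $i$. Moreover, $1/t$, $\delta$, $\zeta$, $\lambda_0-1$, $x_0-z$, $\|\nabla g\|$ and $\|\partial_tu\|$ are small.
\smallskip

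Since $Z,\nabla W\in\dot H^{-1}$ and the bubbles are decoupled, the implicit function theorem gives such a decomposition whenever $u$ is close in $\dot H^1$ to a sum $U$ as above. It is locally unique and depends continuously on $u$. The parameters are $C^1$ in time because $Z,\nabla W\in L^2$. We measure errors by
\[
\bd=\e+\|\nabla g\|+\|\partial_tu\|,\qquad\br=R^{1/2}+\bd^{\bar p-1}+|\lambda_0-1|+|x_0-z| .
\]
Define the momenta, the remaining velocity and the exponential modes by
\begin{gather*}
P_j=-\la(\nabla W)^{[j]},\partial_tu\ra,\qquad s_j=-\la(\Lambda W)^{[j]},\partial_tu\ra,\\
\dot g=\partial_tu+\frac1a\sum_jP_j\cdot(\nabla W)^{[j]},\qquad\alpha_i^\pm=\la Y^{[i]},\partial_tu\ra\pm\frac\nu{\lambda_i}\la Y^{[i]},g\ra .
\end{gather*}
With $K=|P|^2/(2a)$, Lemma \ref{inter}(b) gives
\begin{equation}\label{kin}
\|\partial_tu\|^2=2K+\|\dot g\|^2+O(R\bd^2),\qquad|s_j|\leq\sqrt b\,\|\dot g\|+CR\bd .
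\end{equation}

\begin{prop}\label{modul}
Under {\rm(H)}, we have $|\lambda_i'|+|x_i'|\lesssim\bd$ and
\begin{gather}
ax_j'=P_j+O(\br\bd),\qquad|b\lambda_j'-s_j|\leq\varrho\|\dot g\|+C\br\bd,\label{mod1}\\
(\alpha_i^\pm)'=\pm\frac\nu{\lambda_i}\alpha_i^\pm+O\Big(\frac{\br\bd}{\lambda_i}\Big).\label{mod2}
\end{gather}
\end{prop}

\begin{proof}
Let $v=\sum_i(|\lambda_i'|+|x_i'|)$. We have
\[
\partial_tg=\partial_tu+\sum_k\big(\lambda_k'(\Lambda W)^{[k]}+x_k'\cdot(\nabla W)^{[k]}\big),
\]
and $\partial_t\varphi^{[i]}=-\lambda_i^{-1}(\lambda_i'(\Lambda+1)\varphi+x_i'\cdot\nabla\varphi)^{[i]}$. Also $|\la\psi^{[i]},g\ra|\lesssim\lambda_i\|\psi\|_r\|\nabla g\|$ for any $\psi$. If $\varphi$ is $Z$, $Y$ or a component of $\nabla W$, Lemma \ref{inter}(b) therefore yields
\begin{equation}\label{dort}
\frac d{dt}\la\varphi^{[i]},g\ra=\la\varphi^{[i]},\partial_tu\ra+\lambda_i'\la\varphi,\Lambda W\ra+x_i'\cdot\la\varphi,\nabla W\ra+O(\br v).
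\end{equation}
The orthogonality conditions give $v\lesssim\|\partial_tu\|$, the first part of \eqref{mod1}, and
\[
b\lambda_j'-s_j=\la(\Lambda W-Z)^{[j]},\partial_tu\ra+O(\br\bd).
\]
Here $\partial_tu$ may be replaced by $\dot g$, since radial functions are orthogonal to $\nabla W$. This proves \eqref{mod1}.

Next, $\partial_t^2u=\Delta g+f(u)-\Phi$. Lemma \ref{inter} and Taylor's formula give
\begin{equation}\label{lin}
\|f(u)-\Phi-\cV g\|_r\lesssim\e R+R\|\nabla g\|+\|\nabla g\|^{\bar p}\lesssim\br\bd .
\end{equation}
Using $LY=-\nu^2Y$, $|Y^{[i]}|\lesssim|U_i|/\lambda_i$ and Lemma \ref{inter}(b), we obtain
\[
\frac d{dt}\la Y^{[i]},\partial_tu\ra=\frac{\nu^2}{\lambda_i^2}\la Y^{[i]},g\ra+O\Big(\frac{\br\bd}{\lambda_i}\Big).
\]
Together with \eqref{dort} for $\varphi=Y$, this proves \eqref{mod2}.
\end{proof}

The force on a center has size $\e^2/R$, whereas a direct differentiation of $P_j$ produces errors of size $\|\nabla g\|^2/R^2$. We therefore correct the momenta. For this we strengthen our assumption.

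\smallskip
\noindent(H$'$) Assumption (H) holds, $\bd\lesssim\e$ and $|\lambda_0-1|+|x_0-z|\leq R^{1/2}$.
\smallskip

In particular, $\br\lesssim R^{1/2}$ under (H$'$).

\begin{prop}\label{virial}
Assume {\rm(H$'$)}. Let $X(t,x)$ be a vector field, smooth in $x$ and $C^1$ in $t$, supported in $|x|\lesssim R$, with $|\nabla^nX|\lesssim R^{1-n}$ and $|\nabla^n\partial_tX|\lesssim\e R^{-n}$. Suppose that, for some constants $\rho>0$ and $c_j$,
\[
X=\xi_j(t)+c_j(x-x_j(t))\quad\text{on }B(x_j,\rho R),\qquad j=1,\dots,J.
\]
Set $\cA=X\cdot\nabla+\frac12\dv X$ and
\[
\Pi_X=\sum_j(\xi_j\cdot P_j+c_j\lambda_js_j)-\la\partial_tu,\cA g\ra .
\]
Then $\la\partial_tu,\cA g\ra=O(\e^2R)$ and
\begin{equation}\label{vir}
\Pi_X'=\sum_j(\xi_j'\cdot P_j+c_j\lambda_j's_j)-\sum_j(\xi_j\cdot\nabla_{x_j}+c_j\lambda_j\partial_{\lambda_j})V+\cQ_X+O(\e^2R^{1/2}),
\end{equation}
where
\[
\cQ_X=\int\nabla g\cdot(\nabla X)\nabla g-\frac14\int(\Delta\dv X)g^2-\sum_jc_j\int f'(U_j)g^2=O(\|\nabla g\|^2).
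\]
\end{prop}

\begin{proof}
The bounds on $\la\partial_tu,\cA g\ra$ and $\cQ_X$ follow from the H\"older and Sobolev inequalities. Put
\begin{gather*}
\mathcal D_j=\xi_j\cdot\nabla+c_j\big(m+(x-x_j)\cdot\nabla\big),\qquad\cA_1=X\cdot\nabla+\frac mN\dv X,\\
\Gamma_j=\mathcal D_jU_j,\qquad\Gamma_0=0,\qquad\Gamma=\sum_j\Gamma_j .
\end{gather*}
Then $\Pi_X=-\la\partial_tu,\Gamma+\cA g\ra$. On $B(x_j,\rho R)$ we have $\cA_1=\mathcal D_j$ and $\cA=\mathcal D_j+c_j$.

Note that $\Pi_X$ is $-\la\partial_tu,X\cdot\nabla u\ra$ plus the pairing of $\partial_tu$ with an element of $C(\dot H^1)\cap C^1(L^2)$. The first part is differentiated by the local conservation of momentum, and the second by the equation in $\dot H^{-1}$. The result is continuous in $(u,\partial_tu)\in\cE$, so we may compute as if $u$ were smooth.

\emph{Kinetic terms.} Since $\cA$ is antisymmetric and $\|(\partial_t\cA)g\|\lesssim\e\|\nabla g\|$,
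\[
-\la\partial_tu,\partial_t(\Gamma+\cA g)\ra=-\la\partial_tu,\partial_t\Gamma-\cA\partial_tU\ra+O(\e^3).
\]
From $\partial_t\Gamma_j=\mathcal D_j\partial_tU_j+(\xi_j'-c_jx_j')\cdot\nabla U_j$ we get
\[
\partial_t\Gamma_j-\cA\partial_tU_j=\xi_j'\cdot(\nabla W)^{[j]}+c_j\lambda_j'(\Lambda W)^{[j]}+(\mathcal D_j+c_j-\cA)\partial_tU_j .
\]
The last term vanishes on $B(x_j,\rho R)$. By \eqref{point} it is $O(\e R^{-2}\Theta)$, and so is $\cA\partial_tU_0$. By \eqref{norms}, these terms contribute $O(\e^3/R)=O(\e^2R^{1/2})$. The other terms give the first sum in \eqref{vir}.

\emph{Potential terms.} It remains to compute $-\la\Delta g+f(u)-\Phi,\Gamma+\cA g\ra$. Let $h_i=\Gamma_i-\cA_1U_i$ and $h=\sum_ih_i$. By \eqref{point}, $|h_i|\lesssim\Theta$. We have
\[
\Gamma+\cA g=\cA_1u+h+\tfrac1N(\dv X)g .
\]
Since $p+1=N/m$, integration by parts gives
\[
\la f(v),\cA_1v\ra=0,\qquad\la f(v),\cA_1g\ra=-\la g,f'(v)\cA_1v\ra .
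\]
Moreover $\Delta\Gamma_j+f'(U_j)\Gamma_j=0$. The quantity to be computed is therefore
\begin{multline*}
-\la\Delta g,\cA g\ra-\tfrac1N\la f(u)-\Phi,(\dv X)g\ra\\
+\sum_i\la g,f'(U_i)h_i\ra-\la f(u)-\Phi,h\ra+\sum_i\la f(U_i),\cA_1(U-U_i)\ra .
\end{multline*}
The first term equals the first two integrals in $\cQ_X$. In the second, \eqref{lin} allows us to replace $f(u)-\Phi$ by $\cV g$. The $L^{N/2}$ norms of $f'(U_j)$ outside $B(x_j,\rho R)$, and of $f'(U_0)$ on the support of $X$, are $O(R^2)$. Hence the second term gives the last part of $\cQ_X$, up to $O(\e^2R^{1/2})$.

We have $|f(u)-\Phi|\lesssim\cV\Theta+\cV|g|+|g|^p$. By Lemma \ref{inter}(a), the third and fourth terms are thus $O(\e^2R+\e^{p+1})=O(\e^2R)$. In the last sum, the term $i=0$ is $O(\e^2R^2)$ by \eqref{norms}. By Lemma \ref{inter}(c), the term $i=j$ is
\[
\kappa q_j\,(\xi_j\cdot\nabla+mc_j)(U-U_j)(x_j)+O(\e^2R).
\]
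By \eqref{tail} and $U_0(x_j)=A+O(R^{1/2})$, this is $-(\xi_j\cdot\nabla_{x_j}+c_j\lambda_j\partial_{\lambda_j})V+O(\e^2R^{1/2})$.
\end{proof}

\begin{lem}\label{reduced}
Assume {\rm(H$'$)} and let $\bn=\e^{-2}(\|\dot g\|^2+\|\nabla g\|^2)+R^{1/2}$. There are $C^1$ functions
\[
w_j=P_j/\e+O(R^{1/2}),\qquad\beta_j=(1+\delta_j/\ell_j)s_j/\e+O(R^{1/2})
\]
such that
\begin{align}
t\zeta'&=\gamma(y+\zeta)+w/a+O(R^{1/2}),\label{red1}\\
tw'&=m\gamma w-\nabla_{\bx}V(\ell+\delta,y+\zeta)+O(\bn),\label{red2}\\
tR\,\beta_j'&=-(1+\delta_j/\ell_j)\,\partial_{\lambda_j}V(\ell+\delta,y+\zeta)+O(\bn).\label{red3}
\end{align}
\end{lem}

\begin{proof}
Let $\chi$ be a radial cutoff supported in the unit ball and equal to $1$ near $0$. Set $\chi_j=\chi((x-x_j)/(\rho_0R))$. Define $w_j$ by $v\cdot w_j=\Pi_X/(R\e)$ with $X=R\chi_jv$, $v\in\R^N$. Define $\beta_j=\Pi_X/(\ell_jR^2\e)$ with $X=\chi_j(x-x_j)$.

Equation \eqref{red1} follows from \eqref{mod1}. The other two follow from \eqref{vir}, using $R'=-\gamma\e$, $t\e=R$ and the homogeneity of $V$. For \eqref{red3}, note that $|\lambda_j's_j|\lesssim\e^2\bn$ by \eqref{kin} and \eqref{mod1}.
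\end{proof}

\section{Coercivity of the energy}

We next expand the conserved quantity $E_0=E(u,\partial_tu)-(J+1)E(W,0)$. Let $|\alpha|=\max_{i,\pm}|\alpha_i^\pm|$ and
\[
Q=\frac12\|\dot g\|^2+\frac12\int\big(|\nabla g|^2-\cV g^2\big).
\]

\begin{prop}\label{energy}
There is $c_Z>0$, depending only on $N$ and $Z$, such that under {\rm(H)}
\begin{gather}
E_0=K+V+Q+O(\br\bd^2),\label{en1}\\
Q\geq\tfrac12\|\dot g\|^2+\tfrac14c_Z\|\nabla g\|^2-C|\alpha|^2.\label{en2}
\end{gather}
\end{prop}

We first need a localized bound for one bubble, a variant of those in \cite[Section 2]{JM}.

\begin{lem}\label{coer}
There is $c_Z\in(0,1)$ such that, for every $c>0$, the following holds for $\rho$ large. If $\mathcal O\subset\R^N$ satisfies $|B(0,\rho)\setminus\mathcal O|\leq1/\rho$, and $g\in\dot H^1$ is orthogonal to $Z$ and $\nabla W$, then
\[
(1-c_Z)\int_{\mathcal O}|\nabla g|^2-\int f'(W)g^2+(\nu^2+1)\la Y,g\ra^2\geq-c\|\nabla g\|^2 .
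\]
\end{lem}

\begin{proof}
The form $\la Lg,g\ra+(\nu^2+1)\la Y,g\ra^2$ is nonnegative and vanishes only on the kernel of $L$. It is thus positive on nonzero $g$ orthogonal to $Z$ and $\nabla W$. Since $g\mapsto\int f'(W)g^2$ is weakly continuous, the form is at least $c_Z\|\nabla g\|^2$ on that subspace.

Suppose that the lemma fails along $\rho_n\to\infty$, $\mathcal O_n$ and $g_n$, with $\|\nabla g_n\|=1$ and $g_n\rightharpoonup g$. Then $\mathbf 1_{\mathcal O_n}\nabla g_n\rightharpoonup\nabla g$. By lower semicontinuity, the form at $g$ is at most $c_Z\|\nabla g\|^2-c$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
We have $\lambda_i^{-1}|\la Y^{[i]},g\ra|\lesssim|\alpha|$. Apply Lemma \ref{coer}, after rescaling, to each bubble $U_i$ and its region $\Omega_i$. These regions are disjoint, so summation gives \eqref{en2}.

By Taylor's formula, Lemma \ref{inter}(a),(b) and \eqref{kin},
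\[
E(u,\partial_tu)=E(U,0)+K+Q+O(\br\bd^2).
\]
On $\Omega_i$, \eqref{point} gives
\[
\Big|F(U)-\sum_kF(U_k)-\sum_{k\neq k'}f(U_k)U_{k'}\Big|\lesssim\cV\Theta^2+\Theta^p|U_i| ,
\]
and the integral of the right-hand side over $\Omega_i$ is $O(\e^2R)$. Since $\la\nabla U_i,\nabla U_k\ra=\la f(U_k),U_i\ra$, we find
\[
E(U,0)=(J+1)E(W,0)-\sum_{i<k}\la f(U_k),U_i\ra+O(\e^2R).
\]
Lemma \ref{inter}(c), \eqref{tail} and $U_0(x_j)=A+O(\br)$ now give \eqref{en1}.
\end{proof}

\section{A Sundman inequality}

This section contains the monotonicity formula behind both theorems. Let
\[
I=a|\bx|^2\approx R^2,\qquad K_\perp=K-\frac{(\bx\cdot P)^2}{2I}\geq0 .
\]
Thus $I$ is the moment of inertia of the cluster, and $K_\perp$ is the kinetic energy of the non-homothetic part of its motion.

\begin{prop}\label{sundman}
Assume {\rm(H$'$)}. There is a $C^1$ function $D=\bx\cdot P+O(\e R^2)$ such that, for some $c>0$,
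\begin{equation}\label{su1}
\mathcal N:=D'+2mE_0-(1+m)\frac{D^2}I\geq c\big(K_\perp+\|\dot g\|^2+\|\nabla g\|^2\big)-C\big(|\alpha|^2+\e^2R^{1/2}\big).
\end{equation}
The function $S=I^{-m}\big(E_0-\frac{D^2}{2I}\big)$ satisfies
\begin{equation}\label{su2}
S=\frac{V+Q+K_\perp}{I^m}+O(R^{1/2}),\qquad S'=-\frac{D}{I^{1+m}}\,\mathcal N+O\Big(\frac{R^{1/2}}t\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $\psi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For small $\varsigma>0$, put $X_0(x)=\psi(\varsigma\log|x|)\,x$. The symmetric matrix $\nabla X_0$ is the identity on $B(0,1)$ and is $\geq-C\varsigma$ everywhere. Also $|\Delta\dv X_0|\leq C\varsigma|x|^{-2}$. By Hardy's inequality,
\begin{equation}\label{X0}
\int\nabla g\cdot(\nabla X_0)\nabla g-\frac14\int(\Delta\dv X_0)g^2\geq\int_{B(0,1)}|\nabla g|^2-C\varsigma\|\nabla g\|^2 ,
\end{equation}
with $C$ independent of $\varsigma$. Set $\rho_1=\max_j|y_j|+2\rho_0$, $\rho=\rho_0e^{-1/\varsigma}$ and
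\[
X=\rho_1R\,X_0\Big(\frac x{\rho_1R}\Big)+\sum_j\rho R\,X_0\Big(\frac{x-x_j}{\rho R}\Big).
\]
The $j$-th term of the sum is supported in $\overline{\Omega_j}$, so $X=x_j+2(x-x_j)$ on $B(x_j,\rho R)$. Proposition \ref{virial} applies with $\xi_j=x_j$ and $c_j=2$. We define $D=\Pi_X$, and then $D=\bx\cdot P+O(\e R^2)$.

Each ball $B(x_j,\rho R)$ is counted twice when \eqref{X0} is applied to the terms of $X$. Since $\rho R/\lambda_j\to\infty$, Lemma \ref{coer} gives, for large $t$,
\[
\cQ_X\geq2\sum_j\Big(\int_{B(x_j,\rho R)}|\nabla g|^2-\int f'(U_j)g^2\Big)-C\varsigma\|\nabla g\|^2\geq-C\varsigma\|\nabla g\|^2-C|\alpha|^2 .
\]
By \eqref{kin}, \eqref{mod1} and $\varrho\leq\sqrt b/(4J)$,
\[
2\sum_j\lambda_j's_j\geq-\tfrac12\|\dot g\|^2-C\e^2R^{1/2}.
\]
The field $X$ acts on $V$ through the dilation in \eqref{defV}. Hence \eqref{vir} and \eqref{mod1} read
\[
D'=2K-2mV+2\sum_j\lambda_j's_j+\cQ_X+O(\e^2R^{1/2}).
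\]
We eliminate $V$ by \eqref{en1} and use $D^2/I=2(K-K_\perp)+O(\e^2R)$. This yields
\[
\mathcal N=2(1+m)K_\perp+2mQ+2\sum_j\lambda_j's_j+\cQ_X+O(\e^2R^{1/2}).
\]
Now \eqref{su1} follows from \eqref{en2} once $\varsigma$ is small compared with $c_Z$.

The first formula in \eqref{su2} is a restatement of \eqref{en1}. For the second, differentiate $S$ and use $|E_0|\lesssim\e^2$, $|D|\lesssim\e R$ and $I'=2D+O(\e R^{3/2})$, which comes from \eqref{mod1}.
\end{proof}

\section{Bootstrap argument: proof of Theorem \ref{main}}\label{secboot}

In this section $(y,\mu)$ is a normalized nondegenerate central configuration, and all solutions are $\cG$-invariant. By uniqueness of the decomposition, $\delta$ and $\beta$ lie in the invariant subspace $\mathbb E\subset\R^J$, while $\zeta$ and $w$ lie in the space $\mathbb F$ of equivariant elements of $(\R^N)^J$. The Hessian of $V$ respects these spaces, and $H_{\lambda\lambda}$ is invertible on $\mathbb E$ by \eqref{hess}.

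We begin with the linearized motion of the centers. On $\mathbb F\times\mathbb F$, let
\[
\mathcal M(\zeta,\varpi)=\Big(\gamma\zeta+\frac\varpi a,\ m\gamma\varpi-\big(H_{xx}-H_{x\lambda}H_{\lambda\lambda}^{-1}H_{\lambda x}\big)\zeta\Big).
\]
Fix $\theta\in(0,\gamma/6]$ such that $\mathcal M+\frac32\theta$ has no eigenvalue on the imaginary axis. Set
\[
\eta=t^{-\theta},\qquad\text{so that}\quad R^{1/2}\leq\eta^3 .
\]
Let $\mathbb F^\pm$ be the spectral subspaces of $\mathcal M+\frac32\theta$ corresponding to positive and negative real parts. Choose scalar products on them for which $\pm(\mathcal M+\frac32\theta)$ is positive definite. Finally, let $(v_n)$ be an orthonormal eigenbasis of the negative spectral subspace of $H_{\lambda\lambda}$ in $\mathbb E$, with eigenvalues $-b\nu_n^2$, $\nu_n>0$.

For a solution satisfying (H$'$), we define
\begin{gather*}
\varpi=w+a\gamma y-R\,H_{x\lambda}H_{\lambda\lambda}^{-1}\beta,\qquad\eta^{-3/2}(\zeta,\varpi)=\mathfrak s^++\mathfrak s^-,\quad\mathfrak s^\pm\in\mathbb F^\pm,\\
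\mathfrak a_i^\pm=\frac{\alpha_i^\pm}{\e\eta^{3/2}},\qquad\mathfrak g_n^\pm=\frac{v_n\cdot(\beta/b\pm\nu_n\delta)}\eta .
\end{gather*}
The last term in $\varpi$ removes the effect of the oscillating scales on the centers. We call $\mathfrak a_i^\pm$, $\mathfrak g_n^\pm$ and $\mathfrak s^\pm$ the \emph{blocks}. We collect those of each sign in a vector $\fx^\pm$, and we let $|\fx^\pm|_\infty$ be the largest norm of a block.

Constants are fixed in the order $\varrho$, $M$, $T_0$. The letter $C_*$ denotes constants that depend only on $N$, $z$ and the configuration. Other constants may also depend on $Z$ and $M$, but not on $T_0$, $T$ or the data.

Let $\mathbb B$ be the closed unit ball, for $|\cdot|_\infty$, of the space of triples $\fx=(\mathfrak a,\mathfrak g,\mathfrak s)$, where $\mathfrak a\in\R^{J+1}$ is $\cG$-invariant, $\mathfrak g=(\mathfrak g_n)$ and $\mathfrak s\in\mathbb F^-$. Given $T>T_0$ and $\fx\in\mathbb B$, we set at time $T$
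\[
(\lambda_0,x_0)=(1,z),\quad\delta=0,\quad(\zeta,\varpi^0)=\eta^{3/2}\mathfrak s,\quad\beta^0=b\eta\sum_n\mathfrak g_nv_n ,
\]
and we take the data $u(T)=U$ and
\begin{equation}\label{data}
\partial_tu(T)=\frac\e a\sum_j(a\gamma y_j-\varpi_j^0)\cdot(\nabla W)^{[j]}-\frac\e b\sum_j\beta_j^0(\Lambda W)^{[j]}+\e\eta^{3/2}\sum_i\mathfrak a_iY^{[i]} .
\end{equation}
They are $\cG$-invariant and depend continuously on $\fx$. By Lemma \ref{inter}(b),
\begin{equation}\label{init}
g(T)=0,\quad\|\dot g(T)\|\leq C_*\e\eta,\quad\fx^-(T)=\fx+o(1),\quad|\fx^+(T)|_\infty\leq1+o(1),
\end{equation}
where $o(1)\to0$ uniformly as $T_0\to\infty$. The bootstrap assumptions are
\begin{gather}
\|\partial_tu\|\leq M\e,\quad\|\nabla g\|+\|\dot g\|\leq M\e\eta,\quad|\delta|+|\zeta|\leq M\eta,\quad|\lambda_0-1|+|x_0-z|\leq R^{1/2},\label{B1}\\
|\fx^+|_\infty\leq2,\qquad|\fx^-|_\infty\leq2.\label{B2}
\end{gather}

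\begin{prop}\label{boot}
One can choose $\varrho$, $M$ and $T_0$ so that the following holds. Suppose that the solution with data \eqref{data} satisfies \eqref{B1} and \eqref{B2} on $[\tau,T]$, where $\tau\geq T_0$. Then \eqref{B1} holds there with the right-hand sides divided by $2$. Moreover, every block $\mathfrak b^\pm$ of $\fx^\pm$ satisfies
\begin{equation}\label{out}
\pm\frac d{dt}|\mathfrak b^\pm|>0\qquad\text{whenever }|\mathfrak b^\pm|\geq\tfrac12 .
\end{equation}
\end{prop}

\begin{proof}
Assumption (H$'$) holds, and $\bn\lesssim\eta^2$. From \eqref{B2} we get
\begin{equation}\label{conseq}
|\alpha|\lesssim\e\eta^{3/2},\qquad|\zeta|+|P/\e+a\gamma y|\lesssim\eta^{3/2},\qquad|v_n\cdot\delta|\leq C_*\eta .
\end{equation}

\emph{Improvement of \eqref{B1}.} By \eqref{conseq}, $K_\perp\lesssim\e^2\eta^3$ and $D=-(a\gamma|y|^2+o(1))\e R<0$. Hence $-D/I^{1+m}\approx1/(t\e^2)$, and Proposition \ref{sundman} gives $S'\geq-C\eta^3/t$. Therefore
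\[
S(t)\leq S(T)+C\eta(t)^3 .
\]
By homogeneity, $V/I^m$ is a function of $(\ell+\delta,y+\zeta)$, and $(\ell,y)$ is a critical point of it. Taylor's formula, \eqref{su2} and \eqref{conseq} give
\[
(a|y|^2)^mS=V(\ell,y)+\tfrac12\delta\cdot H_{\lambda\lambda}\delta+\e^{-2}Q+O(\eta^{5/2}).
\]
At time $T$ we have $\delta=0$ and $\e^{-2}Q\leq C_*\eta^2$. Since $\eta$ is decreasing, it follows that
\[
\tfrac12\delta\cdot H_{\lambda\lambda}\delta+\e^{-2}Q\leq C_*\eta^2+C\eta^{5/2}\quad\text{on }[\tau,T].
\]
The matrix $H_{\lambda\lambda}$ is positive definite on the orthogonal complement of the $v_n$ in $\mathbb E$. Using \eqref{conseq} and \eqref{en2}, and taking $T_0$ large, we conclude that
\begin{equation}\label{key}
\|\dot g\|^2+c_Z\|\nabla g\|^2+\e^2|\delta|^2\leq C_*\e^2\eta^2 .
\end{equation}
Then \eqref{kin} gives $\|\partial_tu\|\leq C_*\e$. Proposition \ref{modul} gives $|\lambda_0-1|+|x_0-z|\lesssim\int_t^T\e\lesssim R$. All the bounds in \eqref{B1} are thus improved if $M$ is large in terms of $C_*$ and $c_Z$.

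\emph{Proof of \eqref{out}.} By \eqref{mod2} and $R^{1/2}\leq\eta^3$,
\[
\lambda_i(\mathfrak a_i^\pm)'=\pm\nu\mathfrak a_i^\pm+o(1),
\]
which settles these blocks. Next, we expand \eqref{red2} and \eqref{red3} using \eqref{ccV}:
\begin{align*}
tw'&=m\gamma(w+a\gamma y)-H_{xx}\zeta-H_{x\lambda}\delta+O(\eta^2),\\
tR\,\beta'&=-H_{\lambda\lambda}\delta-H_{\lambda x}\zeta+O(\eta^2).
\end{align*}
The terms containing $\delta$ cancel in $t\varpi'$. With \eqref{red1}, we obtain $t(\zeta,\varpi)'=\mathcal M(\zeta,\varpi)+O(\eta^2)$. Hence
\[
t(\mathfrak s^\pm)'=(\mathcal M+\tfrac32\theta)\mathfrak s^\pm+O(\eta^{1/2}),
\]
which settles the blocks $\mathfrak s^\pm$.

Finally, $tR\,\delta_j'=\lambda_j'/\e+O(R)$ and $s_j/\e=\beta_j+O(\eta^2)$. By \eqref{mod1} and \eqref{key},
\[
|tR\,\delta'-\beta/b|\leq C_*\varrho\eta+C\eta^2 .
\]
Since also $tR\,\beta'=-H_{\lambda\lambda}\delta+O(\eta^{3/2})$, we get
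\[
\big|tR\,(\mathfrak g_n^\pm)'\mp\nu_n\mathfrak g_n^\pm\big|\leq\nu_nC_*\varrho+o(1).
\]
The constant $C_*$ does not depend on $Z$, so we can fix $\varrho$ at the outset with $C_*\varrho\leq\frac14$. This proves \eqref{out}.
\end{proof}

It remains to choose the data.

\begin{prop}\label{shoot}
For every $T>T_0$ there is $\fx\in\mathbb B$ such that the solution with data \eqref{data} exists on $[T_0,T]$ and satisfies \eqref{B1} there.
\end{prop}

\begin{proof}
We solve backwards from $T$, where \eqref{B1} and \eqref{B2} hold strictly. By \eqref{init} and \eqref{out}, $|\fx^+|_\infty$ stays below $\frac32$. By Proposition \ref{boot} and Lemma \ref{cauchy}, the solution continues to exist and to satisfy \eqref{B1} as long as $t\geq T_0$ and $|\fx^-|_\infty<2$.

Suppose that the claim fails. Then for every $\fx\in\mathbb B$ there is a largest time $\tau(\fx)\in(T_0,T]$ at which $|\fx^-|_\infty\geq\frac12$. By \eqref{out}, $|\fx^-|_\infty>\frac12$ just before $\tau(\fx)$. Continuous dependence on the data then shows that $\tau$ is continuous. So is the map
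\[
\mathbb B\to\partial\mathbb B,\qquad\fx\mapsto-\frac{\fx^-(\tau(\fx))}{|\fx^-(\tau(\fx))|_\infty}.
\]
On $\partial\mathbb B$ we have $\tau=T$, and the map equals $-\fx+o(1)$ by \eqref{init}. It therefore has no fixed point, contrary to Brouwer's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u_n$ be given by Proposition \ref{shoot} for a sequence $T_n\to\infty$, and let $x_j^n$ be its centers. By \eqref{B1}, the two estimates of the theorem hold for $u_n$ and $x_j^n$ on $[T_0,T_n]$, uniformly in $n$. The $x_j^n$ are uniformly Lipschitz by Proposition \ref{modul}, so a subsequence converges locally uniformly.

On each compact time interval, $(u_n,\partial_tu_n)$ stays within $C\eta(T_0)$ of a compact set of sums of $J+1$ bubbles. For $T_0$ large, Lemma \ref{cauchy} and a diagonal argument give a solution $u$ on $[T_0,\infty)$ that is the weak limit of a subsequence at each time. The estimates pass to this limit. The last assertion is Lemma \ref{ring}.
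\end{proof}

\section{The limiting shape: proof of Theorem \ref{converse}}

Let $u$ be as in Theorem \ref{converse}. After modulation, (H) holds for large $t$, and $\delta,\zeta,\bd,\br\to0$. In particular $E_0=0$, so \eqref{kin} and Proposition \ref{energy} give
\begin{equation}\label{apriori}
\bd\lesssim\e+|\alpha| .
\end{equation}

\begin{lem}
For large $t$, assumption {\rm(H$'$)} holds and $|\alpha|\lesssim\e R^{1/2}$.
\end{lem}

\begin{proof}
Let $\alpha^\pm=\max_i|\alpha_i^\pm|$. By \eqref{mod2} and \eqref{apriori},
\[
\lambda_i(\alpha_i^\pm)'=\pm\nu\alpha_i^\pm+o(\e+\alpha^++\alpha^-).
\]
Suppose that $\alpha^+>\max(\e,\alpha^-)$ at some large time. While this inequality holds, $\alpha^+$ increases, $\e$ decreases, and $\alpha^-$ decreases whenever it exceeds $\alpha^+/2$. The inequality therefore persists, which contradicts $\alpha^+\to0$. Hence $\alpha^+\leq\max(\e,\alpha^-)$ for large $t$. It follows that $\alpha^-$ decays at an exponential rate whenever $\alpha^-\geq\e$. Thus $|\alpha|\leq\e$ for large $t$, and $\bd\lesssim\e$.

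Proposition \ref{modul} now gives $|\lambda_0-1|+|x_0-z|\lesssim\int_t^\infty\e\lesssim R$, so (H$'$) holds. The error in \eqref{mod2} is then $O(\e R^{1/2}/\lambda_i)$. Repeating the comparison with a large multiple of $\e R^{1/2}$ in place of $\e$ gives the bound on $|\alpha|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Since $E_0=0$ and $D^2/I=2(K-K_\perp)+O(\e^2R)$, inequality \eqref{su1} gives $D'\geq cK-C\e^2R^{1/2}$. By \eqref{mod1}, Cauchy--Schwarz and $y\neq0$,
\[
\int_t^{2t}K\gtrsim\frac{|\bx(2t)-\bx(t)|^2}t-C\e R^2\gtrsim\e R .
\]
As $D\to0$, integration from infinity yields $-D\gtrsim\e R$. Proposition \ref{sundman} then gives
\[
S'\geq\frac{c\,\bn-CR^{1/2}}t .
\]
Since $S$ is bounded, $\int^\infty\bn\,dt/t<\infty$.

We divide \eqref{red3} by $t$ and integrate over $[t,2t]$. As $\beta$ is bounded, the left-hand side is $O(R)$ after an integration by parts. Letting $t\to\infty$, we find $\nabla_{\bl}V(\ell,y)=0$.

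Next, $w$ is a bounded solution of \eqref{red2} and $m\gamma>0$. Integrating from infinity, we obtain $w\to\nabla_{\bx}V(\ell,y)/(m\gamma)$. By \eqref{red1}, $t\zeta'$ converges to $\gamma y+\nabla_{\bx}V(\ell,y)/(am\gamma)$. This limit vanishes because $\zeta\to0$. We have proved \eqref{ccV}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCLPZ} A. Bulut, M. Czubak, D. Li, N. Pavlovi\'c, X. Zhang, \emph{Stability and unconditional uniqueness of solutions for energy critical wave equations in high dimensions}, Comm. Partial Differential Equations 38 (2013).

\bibitem{CHS} X. Chen, J. Holmer, S. Shen, \emph{Conformal oscillation, a global Kelvin tower, and concentric Type II blow-up for the three-dimensional quintic wave equation}, arXiv:2611.41699.

\bibitem{CGMN} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, \emph{Singularity formed by the collision of two collapsing solitons in interaction for the 2D Keller--Segel system}, preprint (2024).

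\bibitem{CL} C. Collot, Z. Li, \emph{Type II blowup with collapsing solitons in nonradial interaction for 4D energy-critical wave equation}, arXiv:2612.37563.

\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).

\bibitem{dPMPP} M. del Pino, M. Musso, F. Pacard, A. Pistoia, \emph{Large energy entire solutions for the Yamabe equation}, J. Differential Equations 251 (2011).

\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig, F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017).

\bibitem{DKM13} T. Duyckaerts, C. Kenig, F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).

\bibitem{DKM23} T. Duyckaerts, C. Kenig, F. Merle, \emph{Soliton resolution for the radial critical wave equation in all odd space dimensions}, Acta Math. 230 (2023).

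\bibitem{GSW} J. G\'omez, T. Schmid, Y. Wu, \emph{Multisoliton solutions and blow up for the $L^2$-critical Hartree equation}, arXiv:2501.18398.

\bibitem{GJZ} J. Gu, J. Jendrej, L. Zhao, \emph{Construction of multi-bubble solutions for the energy-critical wave equation in dimension four}, arXiv:2606.04449.

\bibitem{HK} S. Hwang, K. Kim, \emph{Construction of infinite time bubble tower solutions to critical wave maps equation}, arXiv:2603.01793.

\bibitem{Js} J. Jendrej, \emph{Construction of two-bubble solutions for the energy-critical NLS}, Anal. PDE 10 (2017).

\bibitem{Jn} J. Jendrej, \emph{Nonexistence of radial two-bubbles with opposite signs for the energy-critical wave equation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 18 (2018).

\bibitem{Jw} J. Jendrej, \emph{Construction of two-bubble solutions for energy-critical wave equations}, Amer. J. Math. 141 (2019).

\bibitem{JKL} J. Jendrej, M. Kowalczyk, A. Lawrie, \emph{Dynamics of strongly interacting kink-antikink pairs for scalar fields on a line}, Duke Math. J. 171 (2022).

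\bibitem{JL} J. Jendrej, A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE 9 (2023).

\bibitem{JM} J. Jendrej, Y. Martel, \emph{Construction of multi-bubble solutions for the energy-critical wave equation in dimension 5}, J. Math. Pures Appl. 139 (2020).

\bibitem{JZZ} J. Jendrej, C. Zhang, L. Zhao, \emph{Rigidity of the multi-bubble solutions to the energy critical wave equation in dimension five}, arXiv:2605.27994.

\bibitem{Ka} I. Kadar, \emph{Smooth finite time singularity formation without quantization}, arXiv:2603.14985.

\bibitem{KM} C. Kenig, F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation}, Acta Math. 201 (2008).

\bibitem{KiM} K. Kim, F. Merle, \emph{Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation}, arXiv:2601.12517.

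\bibitem{MM} Y. Martel, F. Merle, \emph{Construction of multi-solitons for the energy-critical wave equation in dimension 5}, Arch. Ration. Mech. Anal. 222 (2016).

\bibitem{MR} Y. Martel, P. Rapha\"el, \emph{Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem{Me} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).

\bibitem{PRV} A. Pistoia, G. M. Rago, G. Vaira, \emph{One bubble against a ring: new sign-changing solutions of the Brezis--Nirenberg problem}, arXiv:2610.26107.

\bibitem{PV} A. Pistoia, G. Vaira, \emph{Clustering phenomena for linear perturbation of the Yamabe equation}, arXiv:1511.07028.

\bibitem{RS} P. Rapha\"el, J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011).

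\bibitem{Re} O. Rey, \emph{The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990).

\bibitem{Wi} A. Wintner, \emph{The Analytical Foundations of Celestial Mechanics}, Princeton University Press, 1941.

\end{thebibliography}

\end{document}
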